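\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}

\title{Delaunay spheres and the optimal constant in the De~Lellis--M\"uller inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The second fundamental form of every closed connected oriented surface immersed in Euclidean 3-space is shown to satisfy $\|A-\bar Hg\|_{L^2}\leq\sqrt3\,\|A^\circ\|_{L^2}$, and the number $\sqrt3$ cannot be lowered. This determines the optimal constant in the estimate of \textsc{De~Lellis--M\"uller} for nearly umbilical surfaces. The constant is approached by \textsc{Scharrer's} Delaunay spheres, whose two sheets have opposite mean curvatures. The upper bound is proven by means of a Dirac operator. The same constant is optimal in the 3-sphere, whereas no constant works in hyperbolic space. As an application, embedded spheres with Willmore energy at most $8\pi$ have positive total mean curvature. This threshold is sharp, and the Willmore functional has no minimiser among spheres of zero total mean curvature.
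\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a closed, connected, oriented surface and let $f:\Sigma\to\R^3$ be a smooth immersion with Gau{\ss} map $n$, induced metric $g$ and area measure $\mu$. Its second fundamental form, mean curvature and trace free second fundamental form are
\begin{equation*}
A=\langle \dd n,\dd f\rangle,\qquad H=\tfrac12\tr_gA,\qquad A^\circ=A-Hg .
\end{equation*}
Embedded surfaces carry their outer normal, so that $H=1$ on the unit sphere. The Willmore energy, the normalised total mean curvature and the average of $H$ are
\begin{equation*}
\W(f)=\int_\Sigma H^2\,\dd\mu,\qquad
\T(f)=\frac{1}{\sqrt{\area(f)}}\int_\Sigma H\,\dd\mu,\qquad
\bar H=\frac{1}{\area(f)}\int_\Sigma H\,\dd\mu .
\end{equation*}
If $A^\circ$ vanishes, then $H$ is constant and $f$ parametrises a round sphere. \textsc{De~Lellis--M\"uller}~\cite{DM05} made this quantitative by proving that
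\begin{equation}\label{eq:DM}
\int_\Sigma|A-\bar Hg|^2\,\dd\mu\leq C\int_\Sigma|A^\circ|^2\,\dd\mu
\end{equation}
for a universal constant $C$. Their argument does not give a value for $C$. One can take $C=2$ for convex surfaces, but not in general~\cite{CEK23}. To our knowledge, neither the optimal constant nor any explicit admissible constant was known for arbitrary surfaces.

The purpose of this paper is to show that the optimal constant is $3$. The upper bound, which also holds in the unit sphere $\mathbb S^3$, will be proven in Section~\ref{sec:halving}.

\begin{theorem}\label{thm:main}
Every smooth immersion $f$ of $\Sigma$ into $\R^3$ or $\mathbb S^3$ satisfies
\begin{equation}\label{eq:main}
\int_\Sigma|A-\bar Hg|^2\,\dd\mu\leq 3\int_\Sigma|A^\circ|^2\,\dd\mu .
\end{equation}
Equality holds if and only if $f$ parametrises a round sphere, in which case both sides vanish.
\end{theorem}

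For the lower bound we use the \emph{Delaunay spheres} of \textsc{Scharrer}~\cite{Sch22}. They are glued from constant mean curvature pieces of opposite signs and approach a doubly covered round sphere from below the energy level $8\pi$. They were designed for the isoperimetric constrained Willmore problem. Section~\ref{sec:delaunay} shows that they are also extremal for~\eqref{eq:DM}.

\begin{theorem}\label{thm:sharp}
There are smoothly embedded, rotationally symmetric spheres $f_k$ in $\R^3$ with $\W(f_k)<8\pi$ such that
\begin{equation*}
\W(f_k)\to8\pi,\qquad \T(f_k)\to0,\qquad
\frac{\int|A-\bar Hg|^2\,\dd\mu}{\int|A^\circ|^2\,\dd\mu}\,(f_k)\to3 .
\end{equation*}
The constant $3$ is optimal in $\mathbb S^3$ as well. In hyperbolic $3$-space, \eqref{eq:DM} fails for every $C$, even for embedded spheres.
\end{theorem}

The estimate is often written with the area normalised and with $g$ in place of $\bar Hg$. This form depends on the orientation. For the orientation with non-negative total mean curvature, its optimal constant can be read off too.

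\begin{corollary}\label{cor:normalised}
Suppose $f:\Sigma\to\R^3$ has area $4\pi$ and $\Sigma$ is oriented so that $\int_\Sigma H\,\dd\mu\geq0$. Then
\begin{equation*}
\|A-g\|_{L^2(\mu)}\leq 2\,\|A^\circ\|_{L^2(\mu)},
\end{equation*}
and the constant $2$ is optimal.
\end{corollary}

All the difficulty of Theorem~\ref{thm:main} lies in genus zero. For spheres in $\R^3$, the Gau{\ss}--Bonnet theorem gives
\begin{equation}\label{eq:minkowski-identity}
\int_\Sigma|A^\circ|^2\,\dd\mu=2\bigl(\W(f)-4\pi\bigr),\qquad
\int_\Sigma|A-\bar Hg|^2\,\dd\mu=2\int_\Sigma|A^\circ|^2\,\dd\mu+2\bigl(4\pi-\T(f)^2\bigr).
\end{equation}
Thus $C=2$ corresponds to Minkowski's inequality $\T^2\geq4\pi$. Theorem~\ref{thm:main} is equivalent to the following substitute, which needs no convexity.

\begin{corollary}\label{cor:minkowski}
Every smoothly immersed sphere $f$ in $\R^3$ satisfies
\begin{equation}\label{eq:8pi}
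\W(f)+\T(f)^2\geq8\pi,
\end{equation}
with equality only for round spheres.
\end{corollary}

The total mean curvature of an embedded sphere can be negative, see \textsc{Dalphin--Henrot--Masnou--Takahashi}~\cite{DHMT16}. \textsc{Rupp--Scharrer}~\cite[Section~6.4]{RS23} discuss when it is positive and give a sufficient criterion. In Section~\ref{sec:vanishing} we find the exact energy threshold for spheres.

\begin{corollary}\label{cor:threshold}
If $f$ is a smoothly embedded sphere in $\R^3$ with $\W(f)\leq8\pi$, then $\T(f)>0$. For every $\delta>0$, there are smoothly embedded spheres with $\W<8\pi+\delta$ and $\T<0$. Moreover,
\begin{equation}\label{eq:inf}
\inf\{\W(f)\mid f\text{ is a smoothly embedded sphere},\ \T(f)=0\}=8\pi,
\end{equation}
and the infimum is not attained. The last two statements remain true with immersed spheres as competitors.
\end{corollary}

In particular, for embedded spheres with $\W\leq8\pi$ the orientation in Corollary~\ref{cor:normalised} is the outer one. Corollary~\ref{cor:threshold} also complements the work of \textsc{Scharrer--West}~\cite{SW24}, who minimise $\W$ with $\T$ prescribed in the interval $(0,\sqrt{8\pi})$, written here in our normalisation. Since $\T^2\leq\W$ by the Cauchy--Schwarz inequality, no embedded sphere with $\T$ outside this interval has energy below $8\pi$. We do not know whether~\eqref{eq:8pi} and the first statement of Corollary~\ref{cor:threshold} extend to higher genus. Theorem~\ref{thm:main} does not require this.

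Estimate~\eqref{eq:DM} is a standard tool in the study of foliations of asymptotically flat manifolds, see for instance \textsc{Metzger}~\cite{Met07}. Its original proof relies on the estimates of \textsc{M\"uller--\v{S}ver\'ak}~\cite{MS95} for conformal parametrisations. Explicit constants have so far been obtained under additional hypotheses. For convex surfaces the value $C=2$ goes back to \textsc{Huisken}, see \textsc{De~Lellis--Topping}~\cite{DT12} and the thesis of \textsc{Perez}~\cite{Per11}. By~\eqref{eq:minkowski-identity}, it extends to every class in which Minkowski's inequality is known. This now includes all embedded mean convex surfaces: following work of \textsc{Topping}~\cite{Top26}, the inequality was recently proven with $|H|$ in place of $H$, see \textsc{Li--Li}~\cite{LL26} and~\cite{MW26}. These results do not bound the signed integral appearing in~\eqref{eq:minkowski-identity} once $H$ changes sign. Near the round sphere in $C^1$, any $C>2$ is admissible by a result of \textsc{Chodosh--Eichmair}, recalled in~\cite{CEK23}. On the other hand, \textsc{Chodosh--Eichmair--Koerber}~\cite{CEK23} showed that $C=2$ fails arbitrarily close to the round sphere in $W^{2,p}\cap C^1$. In their notation, Theorems~\ref{thm:main} and~\ref{thm:sharp} say that the best constant is $c=4$.

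Nearly doubled spheres are a familiar source of counterexamples in this subject. They appear in \cite[Theorem~1.2]{DHMT16}, and examples concerning the optimality of~\eqref{eq:DM} are discussed in~\cite{Per11}. We therefore claim no novelty for the bare lower bound $C\geq3$. The point of this paper is that nothing worse can happen.

The proof of the upper bound can be illustrated on the Delaunay spheres. Their mean curvature is close to $\frac12$ on one sheet and close to $-\frac12$ on the other. Hence $\frac H2+\frac14$ is almost the mean curvature of a round sphere on the first sheet and almost zero on the second. For $\frac H2-\frac14$ the roles are exchanged. The energy $8\pi$ is thereby split into two portions of $4\pi$. It turns out that this splitting has an analogue on an arbitrary immersed sphere. If $\lambda$ is an eigenvalue of a suitable Dirac operator, then $\frac H2+\lambda$ is, up to a conformal factor, the mean curvature of a new surface, and so its square has integral at least $4\pi$. Averaging over the spectrum gives~\eqref{eq:8pi}.

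The tools for this argument are known. The new surfaces are the spin transforms of \textsc{Kamberov--Pedit--Pinkall}~\cite{KPP98}, and we use the Dirac operator in the form of \textsc{Crane--Pinkall--Schr\"oder}~\cite{CPS11}. The bound by $4\pi$ is \textsc{B\"ar's} inequality~\cite{Bar92} with a potential, a special case of the Pl\"ucker estimate of \textsc{Ferus--Leschke--Pedit--Pinkall}~\cite{FLPP01}. A proof is included in Section~\ref{sec:dirac}. The use of a constant spinor as a test function is taken from \textsc{B\"ar}~\cite{Bar98}. The new step is to move exactly half of the mean curvature into the operator.

\section{Surfaces in space forms}\label{sec:surfaces}

\subsection{Integral identities}
Let $f$ be an immersion of $\Sigma$ into the space form of constant curvature $\varepsilon\in\{-1,0,1\}$. Denote by $\kappa_1,\kappa_2$ the principal curvatures and by $K=\kappa_1\kappa_2+\varepsilon$ the Gau{\ss} curvature of $g$. Since $A^\circ$ is orthogonal to $g$,
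\begin{equation}\label{eq:splitting}
|A-sg|^2=|A^\circ|^2+2(H-s)^2\qquad\text{for }s\in\R .
\end{equation}
Hence~\eqref{eq:main} is equivalent to
\begin{equation}\label{eq:scalar}
\int_\Sigma(H-\bar H)^2\,\dd\mu\leq\int_\Sigma|A^\circ|^2\,\dd\mu .
\end{equation}
Moreover, $|A^\circ|^2=2(H^2+\varepsilon-K)$, and the Gau{\ss}--Bonnet theorem implies
\begin{equation}\label{eq:GB}
\int_\Sigma|A^\circ|^2\,\dd\mu=2\int_\Sigma H^2\,\dd\mu+2\varepsilon\area(f)-4\pi\chi(\Sigma).
\end{equation}
For $\varepsilon=0$ and $\chi(\Sigma)=2$, Equations~\eqref{eq:splitting} and~\eqref{eq:GB} give~\eqref{eq:minkowski-identity}.

\subsection{Conformal changes}
Suppose $f$ is an embedding into $\R^3$ enclosing the bounded domain $\Omega$, and $\rho$ is a smooth positive function near $\overline\Omega$. Multiplying the Euclidean metric by $\rho^{-2}$ changes the mean curvature and the area measure into
\begin{equation*}
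\hat H=\rho H-\partial_n\rho,\qquad \dd\hat\mu=\rho^{-2}\,\dd\mu,
\end{equation*}
and leaves $|A^\circ|^2\,\dd\mu$ unchanged. By the divergence theorem,
\begin{equation}\label{eq:conformal}
\int_\Sigma\hat H\,\dd\hat\mu=\int_\Sigma\frac{H}{\rho}\,\dd\mu+\int_\Omega\Delta\Bigl(\frac1\rho\Bigr)\,\dd x .
\end{equation}

\subsection{Quaternionic notation}\label{sec:quaternions}
Let $\mathbb H$ be the quaternions, with conjugation $q\mapsto q^*$. We identify $\R^3$ with $\operatorname{Im}\mathbb H$ and $\mathbb S^3$ with the unit quaternions. For $\mathbb H$-valued $1$-forms put
\begin{equation*}
(\alpha\wedge\beta)(X,Y)=\alpha(X)\beta(Y)-\alpha(Y)\beta(X),
\qquad\text{so that}\qquad(\alpha\wedge\beta)^*=-\beta^*\wedge\alpha^* .
\end{equation*}
The symbol $\dd\mu$ also stands for the area form. Given an immersion $f$ with unit normal $n$, define
\begin{equation*}
(\alpha,N)=
\begin{cases}
(\dd f,\,n)&\text{in $\R^3$, where $\varepsilon=0$},\\
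(f^*\dd f,\,f^*n)&\text{in $\mathbb S^3$, where $\varepsilon=1$}.
\end{cases}
\end{equation*}
Here $f^*$ is the quaternionic conjugate of $f$. Both $\alpha$ and $N$ take values in $\operatorname{Im}\mathbb H$. If $\tau_1,\tau_2$ is a positive orthonormal basis of a tangent plane and $e_i=\alpha(\tau_i)$, then $e_1,e_2,N$ is an orthonormal basis of $\operatorname{Im}\mathbb H$. We choose the sign of $n$ so that $N=e_1e_2$. In particular,
\begin{equation}\label{eq:algebra}
N^2=-1,\qquad \alpha N=-N\alpha,\qquad \alpha\wedge\alpha=2N\,\dd\mu .
\end{equation}
In $\mathbb S^3$ we have $\dd(f^*)=-\alpha f^*$. So in both cases $\dd\alpha=-\varepsilon\,\alpha\wedge\alpha$, and for principal directions $\tau_i$,
\begin{equation*}
\dd N(\tau_i)=\kappa_ie_i-\varepsilon e_iN .
\end{equation*}
Together with~\eqref{eq:algebra}, this yields
\begin{equation}\label{eq:structure}
\dd\alpha=-2\varepsilon N\,\dd\mu,\qquad \alpha\wedge\dd N=2(HN+\varepsilon)\,\dd\mu .
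\end{equation}

\section{The Dirac operator}\label{sec:dirac}

Let $f$ be an immersion into $\R^3$ or $\mathbb S^3$. For smooth $\phi:\Sigma\to\mathbb H$, define $D\phi$ by
\begin{equation}\label{eq:def-D}
D\phi\,\dd\mu=-\alpha\wedge\dd\phi+\tfrac12\,\dd\alpha\,\phi,
\qquad\text{that is,}\qquad
D\phi=e_2\,\partial_{\tau_1}\phi-e_1\,\partial_{\tau_2}\phi-\varepsilon N\phi .
\end{equation}
Up to a constant factor, the principal symbol at $\xi\neq0$ is left multiplication by the non-zero quaternion $\xi_1e_2-\xi_2e_1$. Thus $D$ is elliptic. Since $\alpha^*=-\alpha$, we have
\begin{equation*}
(D\phi)^*\,\dd\mu=-\dd\phi^*\wedge\alpha-\tfrac12\,\phi^*\dd\alpha,
\end{equation*}
and therefore
\begin{equation}\label{eq:green}
\dd(\phi^*\alpha\,\psi)
=\dd\phi^*\wedge\alpha\,\psi+\phi^*\dd\alpha\,\psi-\phi^*\alpha\wedge\dd\psi
=\bigl(\phi^*D\psi-(D\phi)^*\psi\bigr)\,\dd\mu .
\end{equation}
By Stokes' theorem, $D$ is symmetric with respect to the real inner product
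\begin{equation*}
\langle\phi,\psi\rangle=\int_\Sigma\operatorname{Re}(\phi^*\psi)\,\dd\mu .
\end{equation*}
From~\eqref{eq:def-D} and~\eqref{eq:structure} we also record
\begin{equation}\label{eq:D-values}
D1=-\varepsilon N,\qquad DN=-2HN-\varepsilon,\qquad
DH=e_2\,\partial_{\tau_1}H-e_1\,\partial_{\tau_2}H-\varepsilon HN .
\end{equation}

\begin{lemma}[cf.\ \cite{Bar92,FLPP01}]\label{lem:bar}
Suppose $\Sigma$ is a sphere, $V:\Sigma\to\R$ is smooth, and $\phi\not\equiv0$ is a smooth solution of $(D+H)\phi=V\phi$. Then
\begin{equation*}
\int_\Sigma V^2\,\dd\mu\geq4\pi .
\end{equation*}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:pointwise}
\Delta_g\log|\phi|^2\geq K-V^2\qquad\text{on }\{\phi\neq0\}.
\end{equation}
Since $V-H$ is real, \eqref{eq:green} shows that the $\operatorname{Im}\mathbb H$-valued form $\phi^*\alpha\,\phi$ is closed. On a disc where $\phi\neq0$, it is therefore the differential of an immersion $\tilde f$ into $\R^3$. The metric and the Gau{\ss} map of $\tilde f$ are
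\begin{equation*}
\tilde g=|\phi|^4g,\qquad \tilde N=\phi^{-1}N\phi .
\end{equation*}
Put $\eta=\dd\phi\,\phi^{-1}$. Then $\dd\tilde N=\phi^{-1}(\dd N+N\eta-\eta N)\phi$, and the equation for $\phi$ reads
\begin{equation*}
\alpha\wedge\eta=-(V-H+\varepsilon N)\,\dd\mu .
\end{equation*}
By~\eqref{eq:algebra},
\begin{equation*}
\alpha\wedge(N\eta-\eta N)=-N(\alpha\wedge\eta)-(\alpha\wedge\eta)N=2\bigl((V-H)N-\varepsilon\bigr)\,\dd\mu .
\end{equation*}
Adding the second equation in~\eqref{eq:structure}, we obtain
\begin{equation*}
\dd\tilde f\wedge\dd\tilde N
=\phi^*\,\alpha\wedge(\dd N+N\eta-\eta N)\,\phi
=2V\phi^*N\phi\,\dd\mu=2V|\phi|^2\tilde N\,\dd\mu .
\end{equation*}
On the other hand, \eqref{eq:structure} applied to $\tilde f$ says that the left hand side equals $2\tilde H\tilde N|\phi|^4\,\dd\mu$. Hence $\tilde H|\phi|^2=V$. Since $\tilde K\leq\tilde H^2$ for every surface in $\R^3$, the transformation rule for the Gau{\ss} curvature gives
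\begin{equation*}
K-\Delta_g\log|\phi|^2=\tilde K|\phi|^4\leq\tilde H^2|\phi|^4=V^2,
\end{equation*}
which is~\eqref{eq:pointwise}.

Now let $m=\bigl(4\pi-\int_\Sigma V^2\,\dd\mu\bigr)/\area(f)$. By the Gau{\ss}--Bonnet theorem, $K-V^2-m$ has integral zero. So there is a smooth function $u$ with $\Delta_gu=K-V^2-m$. At a maximum point of $|\phi|^2e^{-u}$ we have $\phi\neq0$, and~\eqref{eq:pointwise} yields
\begin{equation*}
0\geq\Delta_g\bigl(\log|\phi|^2-u\bigr)\geq m .\qedhere
\end{equation*}
\end{proof}

\section{Halving the mean curvature}\label{sec:halving}

In this section we prove Theorem~\ref{thm:main} in the form~\eqref{eq:scalar}. Corollary~\ref{cor:minkowski} follows at the end of the section. Let $\varepsilon\in\{0,1\}$.

\subsection{Positive genus}
If $\chi(\Sigma)\leq0$, then~\eqref{eq:GB} implies
\begin{equation}\label{eq:higher-genus}
\int_\Sigma(H-\bar H)^2\,\dd\mu\leq\int_\Sigma H^2\,\dd\mu\leq\frac12\int_\Sigma|A^\circ|^2\,\dd\mu .
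\end{equation}
The right hand side is positive because a closed totally umbilical surface is a sphere. Thus~\eqref{eq:scalar} holds with strict inequality.

\subsection{Genus zero}
Let $\Sigma$ be a sphere and consider the operator
\begin{equation*}
L=D+\frac H2 .
\end{equation*}
It is elliptic and symmetric. Hence the real Hilbert space $L^2(\mu;\mathbb H)$ has an orthonormal basis of smooth eigenfunctions $\phi_j$ with real eigenvalues $\lambda_j$, see \cite[Chapter~III, \S5]{LM89}. These satisfy
\begin{equation*}
(D+H)\phi_j=\Bigl(\frac H2+\lambda_j\Bigr)\phi_j .
\end{equation*}
Define the quadratic polynomial
\begin{equation*}
Q(\lambda)=\int_\Sigma\Bigl(\frac H2+\lambda\Bigr)^2\dd\mu-4\pi
=\area(f)\,(\lambda^2+\bar H\lambda)+\frac14\int_\Sigma H^2\,\dd\mu-4\pi .
\end{equation*}
By Lemma~\ref{lem:bar},
\begin{equation}\label{eq:Q-positive}
Q(\lambda_j)\geq0\qquad\text{for all }j.
\end{equation}

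We average these inequalities with the weights $c_j^2$, where $c_j=\langle1,\phi_j\rangle$. By~\eqref{eq:D-values} we have $L1=\frac H2-\varepsilon N$, and by symmetry $\langle L1,\phi_j\rangle=\lambda_jc_j$. Parseval's identity gives
\begin{align*}
\sum_jc_j^2&=\langle1,1\rangle=\area(f),\\
\sum_j\lambda_jc_j^2&=\langle L1,1\rangle=\frac12\bar H\area(f),\\
\sum_j\lambda_j^2c_j^2&=\langle L1,L1\rangle=\frac14\int_\Sigma H^2\,\dd\mu+\varepsilon\area(f).
\end{align*}
Consequently, using~\eqref{eq:GB} with $\chi(\Sigma)=2$ in the second step,
\begin{equation}\label{eq:deficit}
\begin{split}
\frac{2}{\area(f)}\sum_jQ(\lambda_j)\,c_j^2
&=\int_\Sigma H^2\,\dd\mu+\bar H^2\area(f)+2\varepsilon\area(f)-8\pi\\
&=\int_\Sigma|A^\circ|^2\,\dd\mu-\int_\Sigma(H-\bar H)^2\,\dd\mu .
\end{split}
\end{equation}
The left hand side is non-negative by~\eqref{eq:Q-positive}. This proves~\eqref{eq:scalar}.

\subsection{The case of equality}
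Suppose equality holds in~\eqref{eq:scalar}. Then $\Sigma$ is a sphere, and \eqref{eq:Q-positive}, \eqref{eq:deficit} imply $Q(\lambda_j)c_j=0$ for all $j$. These numbers are the Fourier coefficients of the smooth function $Q(L)1$, so $Q(L)1=0$. Pointwise, both $1$ and $L1$ lie in the real span of $1$ and $N$. By~\eqref{eq:D-values}, the component of
\begin{equation*}
L^21=\frac12DH-\varepsilon DN+\frac H2\Bigl(\frac H2-\varepsilon N\Bigr)
\end{equation*}
in the span of $e_1$ and $e_2$ is $\frac12(e_2\,\partial_{\tau_1}H-e_1\,\partial_{\tau_2}H)$. It must vanish, so $H$ is constant. Equality in~\eqref{eq:scalar} now forces $A^\circ=0$, and $f$ parametrises a round sphere. The converse is clear. This proves Theorem~\ref{thm:main}.\qed\medskip

\textbf{Proof of Corollary~\ref{cor:minkowski}.}
For $\varepsilon=0$, the middle expression in~\eqref{eq:deficit} is $\W(f)+\T(f)^2-8\pi$. We have just seen that it is non-negative and vanishes only for round spheres.\qed

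\section{Delaunay spheres}\label{sec:delaunay}

In this section we prove Theorem~\ref{thm:sharp} and Corollary~\ref{cor:normalised}.

\subsection{Construction}\label{sec:construction}
Denote by $E$ the complete elliptic integral of the second kind. It is continuous on $[0,1]$ with $E(1)=1$. We need the following facts from \cite[Theorems~1.1 and~1.2, Sections~4--7]{Sch22}. For every $c>1$ close to $1$, there are numbers $a>y>0$ with $a-y=c-1$ and an embedded, rotationally symmetric $C^{1,1}$-sphere $S_c$ made of the following pieces.
\begin{itemize}
\item Half a period of a nodoid with $|H|=\frac12$. Its distance to the axis runs from the minimum $c-1$ to the maximum $c+1$, and its area is $4\pi(c+1)E(k_1)$, where $k_1=2\sqrt c/(c+1)$.
\item Half a period of an unduloid with $|H|=\frac1{2a}$. Its distance to the axis runs from the minimum $a-y$ to the maximum $a+y$, and its area is $4\pi a(a+y)E(k_2)$, where $k_2=2\sqrt{ay}/(a+y)$.
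\item Two concentric hemispheres of radii $c+1$ and $a+y$.
\end{itemize}
The nodoid and the unduloid are joined along their narrowest parallels, and the hemispheres are attached along the widest parallels. We place the centre of the hemispheres at the origin and the hemispheres in $\{x_3\geq0\}$. The other two pieces then lie in $\{x_3\leq0\}$. There holds
\begin{equation}\label{eq:below}
\W(S_c)<8\pi .
\end{equation}
As $c\downarrow1$, we have $a\to1$ and $y\to1$, the enclosed volume tends to $0$, and $S_c$ converges as a varifold to $\partial B_2(0)$ with multiplicity two. Since $H$ is uniformly bounded, the monotonicity formula shows that $S_c\to\partial B_2(0)$ also in Hausdorff distance.

\subsection{Total mean curvature computation}
The axis meets $S_c$ only in the poles of the two hemispheres. So the outer normals at the poles are opposite, and $H$ is positive on the larger hemisphere and negative on the smaller one. Along the widest parallel of the nodoid or the unduloid, the mean curvature vector points towards the axis. The same is true for the adjacent hemisphere. As the normal is continuous, $H$ has the same sign on each of the two Delaunay pieces as on the hemisphere attached to it. It follows that
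\begin{align*}
\Bigl|\int_{S_c}H\,\dd\mu\Bigr|&=2\pi\Bigl|(c+1)\bigl(1+E(k_1)\bigr)-(a+y)\bigl(1+E(k_2)\bigr)\Bigr|,\\
\W(S_c)&=4\pi+\pi(c+1)E(k_1)+\pi\Bigl(1+\frac ya\Bigr)E(k_2).
\end{align*}
Since $k_1,k_2\to1$, we infer
\begin{equation}\label{eq:limits}
\int_{S_c}H\,\dd\mu\to0,\qquad \area(S_c)\to32\pi,\qquad \W(S_c)\to8\pi\qquad\text{as }c\downarrow1 .
\end{equation}

The surface $S_c$ is smooth away from three circles. Near each of them, the profile curve is a $C^{1,1}$-graph over the axis. Mollifying these graphs locally gives smooth rotationally symmetric spheres that converge to $S_c$ in $C^1\cap W^{2,2}$. This convergence preserves embeddedness, and area, volume, total mean curvature and Willmore energy are continuous under it. Choosing $c_k\downarrow1$ and sufficiently fine mollifications, we obtain smooth embeddings $f_k$ which satisfy~\eqref{eq:below} and~\eqref{eq:limits}, converge to $\partial B_2(0)$ in Hausdorff distance, and enclose volumes tending to $0$.\medskip

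\textbf{Proof of Theorem~\ref{thm:sharp}.}
By~\eqref{eq:minkowski-identity} and~\eqref{eq:limits}, the quotient in the theorem equals
\begin{equation*}
2+\frac{4\pi-\T(f_k)^2}{\W(f_k)-4\pi}\longrightarrow3 .
\end{equation*}

For $\mathbb S^3$, fix $k$ and regard $f_k$ as a surface in the metric $4(1+s^2|x|^2)^{-2}\,\dd x^2$, $s>0$. This metric has constant curvature $s^2$ and converges smoothly on compact sets to a flat metric as $s\downarrow0$. Both sides of~\eqref{eq:DM} are scale invariant. Hence any constant that is admissible in $\mathbb S^3$ is admissible for each $f_k$ in $\R^3$, and so it is at least $3$.

For hyperbolic space, we use the ball model, where $\rho=(1-|x|^2)/2$. Fix $0<s<1$ and consider the surfaces $\frac s2f_k$ for large $k$. They converge in Hausdorff distance to $\partial B_s(0)$, a sphere of hyperbolic radius $r$ with $\sinh r=2s/(1-s^2)$. Thus $\rho$ converges uniformly on them to the constant $(1-s^2)/2$. Their hyperbolic areas therefore tend to $8\pi\sinh^2r$. The Euclidean integrals $\int|H|\,\dd\mu$ are bounded, while $\int H\,\dd\mu$ and the enclosed volumes tend to $0$. By~\eqref{eq:conformal}, it follows that $\int\hat H\,\dd\hat\mu\to0$. The conformally invariant integral $\int|A^\circ|^2\,\dd\mu=2(\W(f_k)-4\pi)$ tends to $8\pi$. Equation~\eqref{eq:GB} with $\varepsilon=-1$ now gives
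\begin{equation*}
\int\hat H^2\,\dd\hat\mu\to8\pi+8\pi\sinh^2r=8\pi\cosh^2r .
\end{equation*}
By~\eqref{eq:splitting}, the quotient of the two integrals in~\eqref{eq:DM} tends to $1+2\cosh^2r$. This is unbounded as $s\uparrow1$.\qed\medskip

\textbf{Proof of Corollary~\ref{cor:normalised}.}
By~\eqref{eq:splitting},
\begin{equation}\label{eq:normalised}
\int_\Sigma|A-g|^2\,\dd\mu=\int_\Sigma|A^\circ|^2\,\dd\mu+2\Bigl(\W(f)+4\pi-2\int_\Sigma H\,\dd\mu\Bigr).
\end{equation}
Recall Willmore's inequality $\W(f)\geq4\pi$. If $\chi(\Sigma)\leq0$, then the bracket is at most $2\W(f)$, which by~\eqref{eq:higher-genus} is at most $\int_\Sigma|A^\circ|^2\,\dd\mu$. The estimate follows in this case.

If $\Sigma$ is a sphere, we claim that $\int_\Sigma H\,\dd\mu\geq8\pi-\W(f)$. This is trivial for $\W(f)\geq8\pi$. Otherwise $0<8\pi-\W(f)\leq4\pi$, and~\eqref{eq:8pi} gives
\begin{equation*}
\Bigl(\int_\Sigma H\,\dd\mu\Bigr)^2\geq4\pi\bigl(8\pi-\W(f)\bigr)\geq\bigl(8\pi-\W(f)\bigr)^2 .
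\end{equation*}
The bracket in~\eqref{eq:normalised} is thus at most $3(\W(f)-4\pi)=\frac32\int_\Sigma|A^\circ|^2\,\dd\mu$, which proves the estimate.

Finally, rescale the spheres $f_k$ to area $4\pi$ and orient them as required. Then the right hand side of~\eqref{eq:normalised} tends to $32\pi$, whereas $\int|A^\circ|^2\,\dd\mu$ tends to $8\pi$. So the constant is optimal.\qed

\section{Spheres of vanishing total mean curvature}\label{sec:vanishing}

The proof of Corollary~\ref{cor:threshold} needs two constructions.

\subsection{Inversions}
Let $f$ be a smoothly embedded sphere enclosing $\Omega$, let $x_0$ be a point of its image with maximal third coordinate, and put $p_t=x_0+(0,0,t)$ for $t>0$. Denote by $f^t$ the composition of $f$ with the inversion in the unit sphere about $p_t$, and by $m(t)$ its total mean curvature with respect to the outer normal. By~\eqref{eq:GB} and the conformal invariance of $|A^\circ|^2\,\dd\mu$, we have $\W(f^t)=\W(f)$. Equation~\eqref{eq:conformal} with $\rho=|x-p_t|^2$ reads
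\begin{equation*}
m(t)=\int_\Sigma\frac{H}{|f-p_t|^2}\,\dd\mu+2\int_\Omega\frac{\dd x}{|x-p_t|^4}.
\end{equation*}
In particular, $m$ is continuous. Since $|f-p_t|^2\geq|f-x_0|^2+t^2$ and $H$ is bounded, the first integral is $O(\log\frac1t)$ as $t\downarrow0$. For small $t$, the domain $\Omega$ contains the open ball of radius $t$ about $x_0-(0,0,t)$. This ball lies within distance $3t$ of $p_t$, so the second integral is at least a positive multiple of $1/t$. Therefore,
\begin{equation}\label{eq:inversion-limits}
\lim_{t\downarrow0}m(t)=\infty,\qquad \lim_{t\to\infty}t^2m(t)=\int_\Sigma H\,\dd\mu .
\end{equation}

\subsection{Indented Delaunay spheres}\label{sec:indented}
Let $\delta>0$. For a smooth function $v$ on $\mathbb S^2$ with $|v|<1$, supported in the open upper hemisphere, and for $r$ close to $2$, let
\begin{equation*}
\Gamma(r,v)=\{(r+v(\omega))\,\omega\mid\omega\in\mathbb S^2\}.
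\end{equation*}
Write $M(r,v)$ and $W(r,v)$ for its total mean curvature and its Willmore energy. Both depend continuously on $r$.

Fix $h\in C_c^\infty(\R^2)$ with $h(z)=z_1z_2$ near the origin. On the upper hemisphere put $v_1(\omega)=s^{3/2}h(\omega_1/s,\omega_2/s)$, and extend $v_1$ by zero. As $s\downarrow0$, we have $v_1\to0$ in $C^1\cap W^{2,2}$. The principal curvatures of $\Gamma(2,v_1)$ at its north pole are $\frac12\pm\frac14s^{-1/2}$. We can therefore fix $s$ such that $W(2,v_1)<4\pi+\delta/2$ and $K<0$ near the north pole.

Choose a smooth $\zeta\geq0$, $\zeta\not\equiv0$, supported in this neighbourhood of the north pole. The first variation formula for the total mean curvature gives
\begin{equation*}
\frac{\dd}{\dd t}\Big|_{t=0}M(2,v_1+t\zeta)=\int_{\Gamma(2,v_1)}K\zeta\,\langle\omega,n\rangle\,\dd\mu<0,
\end{equation*}
because $\langle\omega,n\rangle>0$ on a radial graph. For small $t>0$, the function $v_2=v_1+t\zeta$ thus satisfies
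\begin{equation}\label{eq:v12}
v_2\geq v_1,\qquad M(2,v_2)<M(2,v_1),\qquad W(2,v_1)+W(2,v_2)<8\pi+\delta .
\end{equation}

Let $r_c<R_c$ be the radii of the two hemispheres of $S_c$. Replace the smaller one by the upper half of $\Gamma(r_c,v_1)$ and the larger one by the upper half of $\Gamma(R_c,v_2)$. Since $v_2\geq v_1$, the result is again an embedded sphere. Its total mean curvature is
\begin{equation*}
\int_{S_c}H\,\dd\mu+\bigl[M(R_c,v_2)-4\pi R_c\bigr]-\bigl[M(r_c,v_1)-4\pi r_c\bigr],
\end{equation*}
and its Willmore energy is
\begin{equation*}
\W(S_c)+\bigl[W(R_c,v_2)-4\pi\bigr]+\bigl[W(r_c,v_1)-4\pi\bigr].
\end{equation*}
By~\eqref{eq:limits}, these converge to $M(2,v_2)-M(2,v_1)$ and $W(2,v_1)+W(2,v_2)$ as $c\downarrow1$. Take $c$ close to $1$ and mollify as in Section~\ref{sec:delaunay}. In view of~\eqref{eq:v12}, we obtain a smoothly embedded sphere with $\T<0$ and $\W<8\pi+\delta$.\medskip

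\textbf{Proof of Corollary~\ref{cor:threshold}.}
An immersed sphere with $\T=0$ is not round. Hence Corollary~\ref{cor:minkowski} implies
\begin{equation}\label{eq:strict}
\W(f)>8\pi\qquad\text{for every immersed sphere with }\T(f)=0 .
\end{equation}
Let $f$ be an embedded sphere with $\W(f)\leq8\pi$. Applying~\eqref{eq:strict} to $f^t$, we see that $m$ has no zero. By~\eqref{eq:inversion-limits}, $m$ is positive and $\T(f)\geq0$. Using~\eqref{eq:strict} once more, we conclude that $\T(f)>0$.

For each $\delta>0$, Section~\ref{sec:indented} provides an embedded sphere $f$ with $\T(f)<0$ and $\W(f)<8\pi+\delta$. By~\eqref{eq:inversion-limits}, the corresponding function $m$ changes sign. So for some $t>0$, the embedded sphere $f^t$ satisfies $\T(f^t)=0$ and $\W(f^t)<8\pi+\delta$. Together with~\eqref{eq:strict}, this proves~\eqref{eq:inf} and shows that the infimum is not attained, for embedded and for immersed competitors alike.\qed

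\end{document}
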